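\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\BA}{\mathbb A}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CW}{\mathcal W}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\sL}{\mathscr L}
\newcommand{\sP}{\mathscr P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sfy}{\mathsf y}
\newcommand{\sfz}{\mathsf z}
\newcommand{\be}{\mathbf e}
\newcommand{\Hy}{\mathbb H}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\hf}{\tfrac12}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
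\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Periods for arbitrary Arthur parameters]{Automorphic periods on unitary groups and special L-values for arbitrary Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By applying two automorphic descents to a residual Eisenstein series, we prove an exact formula of Ichino--Ikeda type for every cuspidal automorphic representation of $\U(n)\times\U(n+1)$, and more generally for all Bessel periods of cusp forms on unitary groups. No local condition is imposed, and the Arthur parameter need not be generic. The local factors are built from zeta integrals and intertwining operators. Two statements from the endoscopic classification are taken as a running hypothesis.
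\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

W. Zhang \cite[Theorem 1.2]{Zh} proved the conjecture of Ichino--Ikeda \cite{II} and N. Harris \cite{Ha} for tempered cusp forms on $\U(n)\times\U(n+1)$ satisfying several local conditions. Those conditions were later removed in \cite{BP1,BP2,BLZZ,BCZ}, and Liu's extension of the conjecture to Bessel periods \cite{Liu} was proved in \cite{BC}. All these theorems concern tempered representations, whose Arthur parameters are generic. Here we give a period formula for the whole cuspidal spectrum.

\subsection{The non-tempered conjectures.}
Throughout, $E$ is a quadratic extension of a number field $F$, with quadratic character $\eta$, and $\BA=\BA_F$. A \emph{Bessel pair} is a pair of Hermitian spaces $W\subset V$ such that $W^\perp$ is the sum of a line and some hyperbolic planes. It determines a subgroup $H=H_{V,W}=\U(W)\ltimes N$ of $\U(V)$ and a generic character $\be_N$ of $[N]=N(F)\backslash N(\BA)$ (cf. \cite{GGP1}). The case of \cite{Zh} is $\dim V=\dim W+1$, where $N=1$. For irreducible cuspidal automorphic representations $\pi$ of $\U(V)$ and $\sigma$ of $\U(W)$, put
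$$
\sP(\phi,\phi')=\int_{[\U(W)]}\int_{[N]}\phi(uh)\,\overline{\be_N(u)\phi'(h)}\,du\,dh,\qquad \phi\in\pi,\ \phi'\in\sigma .
$$
All adelic groups carry Tamagawa measures.

Let $\psi_\pi,\psi_\sigma$ be the Arthur parameters, and let $S_a$ be the $a$-dimensional irreducible representation of $\mathrm{SL}_2$, with $S_0=0$. Following Gan, Gross and Prasad \cite{GGP2}, the pair $(\psi_\pi,\psi_\sigma)$ is \emph{relevant} if
\begin{equation}\label{rel}
\begin{aligned}
\psi_\pi&=\bigoplus_{i\in A}\tau_i\boxtimes S_{a_i}\oplus\bigoplus_{i\in B}\tau_i\boxtimes S_{a_i-1},\\
\psi_\sigma&=\bigoplus_{i\in A}\tau_i\boxtimes S_{a_i-1}\oplus\bigoplus_{i\in B}\tau_i\boxtimes S_{a_i}
\end{aligned}
\end{equation}
for disjoint finite sets $A,B$, cuspidal representations $\tau_i$ of $\GL_{d_i}(\BA_E)$ and integers $a_i\ge1$. Generic parameters correspond to $a_i=1$ for all $i$.

It is conjectured in \cite[Conjecture 9.1]{GGP2} that $\sP\ne0$ forces relevance. For orthogonal groups, Ichino and Ikeda \cite[Conjecture 3.2]{II} predicted that their formula persists for non-tempered forms, with regularized local factors and an unspecified power of $2$. For unitary groups, Haan \cite{Haan} treated certain theta lifts to $\U(2)\times\U(3)$, and Boisseau \cite{Bo} proved the split analogue, for $\GL_n\times\GL_{n+1}$. For other recent work on the conjectures of \cite{GGP2}, see \cite{CCW,HK}.

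\subsection{Main results.}
We assume the following for all Hermitian spaces $V$ over $E$.
\begin{itemize}
\item[] {\bf RH}: (i) Every irreducible $\Pi\subset L^2([\U(V)])$ has a parameter $\psi=\bigoplus\tau_j\boxtimes S_{n_j}$. The pairs $(\tau_j,n_j)$ are distinct, $\tau_j$ is cuspidal and conjugate self-dual, and $L(s,\tau_j,\As^{(-1)^{\dim V-n_j}})$ has a pole at $s=1$. The parameter gives the infinitesimal character of $\Pi$, and its Satake parameter wherever $E/F$, $\Pi$ and the $\tau_j$ are unramified.

\noindent(ii) The discrete spectrum of $\U(V)$ is multiplicity free.
\end{itemize}
These statements belong to the endoscopic classification (\cite{Mok}, completed in \cite{AGIKMS,HD}). The existence of $\psi$ for every $V$ is \cite[Theorem 2.1]{CZ}. For (ii) the inputs are the multiplicity one property of local packets \cite{Mo2,MR} and Li's inequality \cite{Li}, which reduces the question to quasi-split groups. We know no single reference for the precise form above, so we keep it as a hypothesis. The local Gan--Gross--Prasad conjecture is not used.

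Given \eqref{rel}, write $L_{ij}(s)=L(s,\tau_i\times\tau_j^\vee)$ for the completed L-function, and set
\begin{gather*}
\Delta_V=\prod_{m=1}^{\dim V}L(m,\eta^m),\qquad
L_{AB}=\prod_{i\in A,\,j\in B}L_{ij}\Big(\frac{1+a_i-a_j}2\Big),\\
D_A=\prod_{i\in A}L\big(a_i,\tau_i,\As^{(-1)^{\dim V}}\big)\prod_{\{i,j\}\subset A,\ i\neq j}L_{ij}\Big(\frac{a_i+a_j}2\Big).
\end{gather*}
Define $D_B$ in the same way from $B$ and $W$. All these numbers are finite, and $D_AD_B\ne0$. Put
$$
\sL(\pi,\sigma)=\Delta_V\frac{L_{AB}}{D_AD_B},\qquad \beta=\#\{i\in A\sqcup B: a_i=1\}.
$$
In \S\ref{sec local} we attach to each place $v$ a form $\alpha_v^\natural(\phi_v,\phi_v')\ge0$. It is the squared absolute value of a local Bessel functional, possibly zero. It is constructed from the localizations of $W\subset V$, $\pi$, $\sigma$, the $(\tau_i,a_i)$ and an additive character, and it is proportional to a Haar measure $dh_v$ on $H(F_v)$.

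\begin{thm}\label{thm main}
Assume {\bf RH}, and let $\pi,\sigma$ be any irreducible cuspidal automorphic representations of $\U(V)$ and $\U(W)$.
\begin{itemize}
\item[(1)] If $(\psi_\pi,\psi_\sigma)$ is not relevant, then $\sP=0$.
\item[(2)] Suppose that it is relevant. Let $S$ be a finite set of places containing the bad ones (\S\ref{sec not}). Write the Tamagawa measure of $H(\BA)$ as $\prod dh_v$, with $H(\mathcal O_v)$ of volume one for $v\notin S$. For nonzero decomposable $\phi,\phi'$ unramified outside $S$,
\begin{equation}\label{main}
\frac{|\sP(\phi,\phi')|^2}{\|\phi\|^2\|\phi'\|^2}=2^{-\beta}\,|\sL(\pi,\sigma)|\prod_{v\in S}\frac{\alpha_v^\natural(\phi_v,\phi'_v)}{\|\phi_v\|^2\|\phi'_v\|^2}.
\end{equation}
\end{itemize}
\end{thm}

Since $S$ is arbitrary, the local factor equals $1$ at every good place when $\sP\neq0$.

\begin{remark}
For generic parameters, $\sL(\pi,\sigma)$ is the usual quotient $\Delta_VL(\frac12,\psi_\pi\times\psi_\sigma^\vee)/L(1,\pi\otimes\sigma,\mathrm{Ad})$, and $2^\beta$ is the order of the component group. In general $\beta$ counts only the summands of either parameter that have no partner in the other. A product of L-values of the same shape as $\sL$ occurs in the split case \cite{Bo}.
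\end{remark}

\begin{remark}\label{rem short}
As in \cite{Bo} and \cite{LM}, the local factors come from zeta integrals. We do not prove that an individual $\alpha_v^\natural$ is a regularized integral of matrix coefficients, and we do not describe its non-vanishing in terms of local packets. If $\pi,\sigma$ are tempered and $\sL\neq0$, then \eqref{main} and \cite{BCZ,BC} show that $\prod_v\alpha_v^\natural$ is the product of the normalized Ichino--Ikeda integrals.
\end{remark}

\subsection{Some applications.}
Only the central values in $L_{AB}$ can vanish. Theorem \ref{thm main} therefore has two consequences whose statements do not involve $\alpha_v^\natural$.

\begin{cor}
Assume {\bf RH}. If $\sP\ne0$, then \eqref{rel} holds, and $L(\frac12,\tau_i\times\tau_j^\vee)\ne0$ whenever $i\in A$, $j\in B$ and $a_i=a_j$.
\end{cor}

\begin{cor}
Assume {\bf RH}. Let $(\pi,\sigma)$ and $(\tilde\pi,\tilde\sigma)$ be relevant pairs with the same $A,B,(a_i)$ and with all bad places in $S$. Suppose that $\pi,\sigma,\tau_i$ agree with $\tilde\pi,\tilde\sigma,\tilde\tau_i$ at the places of $S$. For decomposable unit vectors that are unramified outside $S$ and agree at $S$,
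$$|\sP(\phi,\phi')|^2\,|\sL(\tilde\pi,\tilde\sigma)|=|\sP(\tilde\phi,\tilde\phi')|^2\,|\sL(\pi,\sigma)|.$$
\end{cor}

\subsection{Outline of proof.}
Let $k=\sum_{i\in A\sqcup B}d_i$. Taking residues of Eisenstein series, we build a representation $\Pi$ of $\U(Y)$ from $\sigma$ and a representation $X$ of $\U(Z)$ from $\pi$. Here $V\subset Y\subset Z$, and both steps have codimension $k$. We then compute the composite of the two Bessel coefficients on $X$ in two ways.

On the spectral side, the first coefficient is a multiple of the projection of a Poincar\'e series of $\pi$ to the near equivalence class of $\Pi$. The contribution of $\Pi$ to the composite is then a spherical character, which contains $|\sP|^2$ as a factor. On the geometric side, the composite is a Fourier coefficient for the partition $[k,k,1,\dots,1]$. Since $X$ is small, it can be expressed through the constant term of $X$, and so it is an explicit Euler product. Comparing the two sides gives \eqref{main}.

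Several ideas are borrowed. Lapid and Mao \cite{LM} combined a descent with a Rankin--Selberg integral to compute the square of a Whittaker coefficient. The descents are those of \cite{GRS,JZ2}, and detecting residues by periods goes back to \cite{GJR}. In \S\ref{sec fourier} we use the exchange of roots of \cite{GRS}, organized by deforming Whittaker pairs as in \cite{GGS,GGKPS}. The passage to a larger parameter in \S\ref{sec hol} follows the pattern of M\oe glin \cite{Mo1}, and removing poles by a twist is a familiar device of the Langlands--Shahidi method.

\subsection{Structure of this paper.}
Conventions are in \S2 and the residual representations are constructed in \S3. In \S4 we prove part (1) of the theorem. The geometric and spectral computations occupy \S5 and \S6. In \S7 we normalize the local intertwining operators, and in \S8 we define $\alpha_v^\natural$ and prove part (2).

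\part{Global theory}

\section{Measures and notations}\label{sec not}

Fix a nontrivial character $\be$ of $F\backslash\BA$, and scale the Hermitian forms so that the line in $W^\perp$ represents $1$. Let $\Hy$ be the hyperbolic plane. Every space below is the sum of $W$ and a standard space. Flags, generic characters and Weyl group representatives are chosen in the standard part, over $F$, in terms of the dimensions alone. A place is \emph{bad} if it is archimedean, if its residue characteristic is below a constant depending only on $\dim V$, or if one of $E/F$, $\be$, $W$, $\pi$, $\sigma$, $\psi_\pi$, $\psi_\sigma$ ramifies there. We fix $S$ as in the theorem. Global vectors are fixed by the hyperspecial subgroup $K^S$, and local vectors outside $S$ are the normalized spherical ones.

The Lie algebras that occur are sums of copies of $F$, $\ker\tr_{E/F}$, $W$ and $\fu(W)$. We give these their self-dual measures, and we give local groups the corresponding measures without convergence factors. The Tamagawa measure of $\U(V)(\BA)$ is then $(\Delta_V^S)^{-1}\prod_{v\in S}dg_v$ times the probability measure on $K^S$.

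We write $\tau[s]=\tau\otimes|\det|_E^s$, and $\times$, $\rtimes$ for normalized induction. The split center of $\GL_d$ is measured by $\log|\det|_E$. Cuspidal representations of $\GL_d$ are identified with the tensor product of their Whittaker models, with the local inner products given by the mirabolic integrals. Let $\rho$ be cuspidal on $\U(V_1)$, and let $f,f'$ lie in Hermitian dual representations of $\U(V_1')$ induced from twists of $\bigotimes\tau_i\otimes\rho$. By \cite[Proposition 3.1]{Zh},
\begin{equation}\label{pet}
\pair{f,f'}=\frac{\Delta^S_{V_1}}{\Delta^S_{V_1'}}\prod_i\Res_{s=1}L^S_{ii}(s)\prod_{v\in S}\pair{f_v,f'_v}.
\end{equation}

For unitary cuspidal $\tau,\tau'$ we use the following standard facts. The function $L(s,\tau\times\tau'^\vee)$ has no real zero outside $(0,1)$. It has real poles only if $\tau\simeq\tau'$, and these are simple and lie at $0$ and $1$. The partial L-function has no pole at $0$, and the local factors are finite for $s\geq1$. For conjugate self-dual $\tau_i$ we have $L_{ij}=L_{ji}$ and $L_{ii}(s)=L(s,\tau_i,\As^+)L(s,\tau_i,\As^-)$, and neither factor vanishes at $1$.

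Let $L^2_\psi$ be the part of the discrete spectrum with parameter $\psi$. By {\bf RH} it is admissible and multiplicity free. By \cite[Theorem A]{Ra}, $\psi$ is determined by its components at almost all split places. Automorphic forms and sections are smooth and need not be $K$-finite (cf. \cite{La}). Local Bessel functionals are unique up to scalars \cite{AGRS,SZ,GGP1,JSZ}.

\section{Towers of residual representations}

Let $\rho$ be an irreducible cuspidal representation of a unitary group. A \emph{list} is a sequence of distinct pairs $(\tau_i,y_i)$, $1\le i\le l$, with $\tau_i$ conjugate self-dual and cuspidal on $\GL_{d_i}$, and with $y_1\ge\dots\ge y_l\ge\frac12$ in $\frac12\BZ$. Put
$$\CI(s)=\tau_l[s_l]\times\dots\times\tau_1[s_1]\rtimes\rho .$$
For an ordering $w$ of the indices, let $\CI_w(s)$ be obtained by rearranging the factors. The ordering displayed is denoted by $1$.

An automorphic form $\Phi$ has the \emph{type} of the list if its cuspidal components are elements $\Phi_w\in\CI_w(-y)$. Such a form is square integrable by Langlands' criterion \cite[I.4.11]{MW2}. On the unitary factor of any Levi subgroup, its constant term is a sum of forms whose types are sublists.

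The \emph{tower} over $\rho$ is defined as follows. Put $\rho_0=\rho$, and let $\rho_j$ be the space of residues at $s=y_j$ of the Eisenstein series $E(f_s)$, for $f_s\in\tau_j[s]\rtimes\rho_{j-1}$. Let $P_j$ be the inducing parabolic subgroup.

\begin{lem}\label{lem tower}
\begin{itemize}
\item[(1)] The pole of $E(f_s)$ at $y_j$ is at most simple, and $\rho_j$ has the type of the first $j$ pairs.
\item[(2)] For every $\Phi$ of this type, $\pair{\Res_{s=y_j}E(f_s),\Phi}=\pair{f_{y_j},\Phi_{P_j}}$.
\end{itemize}
\end{lem}

\begin{proof}
The cuspidal components of $E(f_s)$ arise from those of $\rho_{j-1}$ by inserting $\tau_j[s]$ or $\tau_j[-s]$, by means of an intertwining operator \cite[II.1.7]{MW2}. For $\tau_j[s]$ this operator is a product of rank one operators for $\tau_j[s]\times\tau_i[-y_i]$. These are holomorphic at $y_j$, because $y_i+y_j\ge1$, and equality forces $\tau_i\not\simeq\tau_j$. So every polar Laurent coefficient $E_{-m}$ has negative exponents and is square integrable.

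A Casimir element $\Omega$ acts on $E(f_s)$ by a scalar $\lambda(s)$ with $\lambda'(y_j)\ne0$. If the pole had order $m\ge2$, then $(\Omega-\lambda(y_j))E_{-m}=0$ and $(\Omega-\lambda(y_j))E_{1-m}=\lambda'(y_j)E_{-m}$. This is impossible for a symmetric operator. Since the pairs are distinct, the various terms remain in different $\CI_w$ at $s=y_j$. Each of them therefore has at most a simple pole, no logarithmic term appears, and (1) follows.

For (2) we use the regularized inner product of $E(f_s)$ and $\Phi$ (see \cite{Zy}, for the diagonal subgroup of $G\times G$). It is a sum of truncated inner products of constant terms, multiplied by integrals of exponentials over translated positive chambers. It is defined and invariant provided that, along each maximal parabolic, no exponent of $E(f_s)$ cancels an exponent of $\Phi$. For generic $s$ it vanishes, since the Hecke eigenvalues differ.

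Consider a maximal parabolic with factor $\GL_p$, at $s=y_j$. If $\tau_j[s]$ does not occur in this factor, the sum of the two central exponents is negative. If it occurs, the sum is at most $-2(p-d_j)y_j$, because $y_j$ is the smallest of $y_1,\dots,y_j$. Thus the only singular exponential integrals come from the summand $f_s$ of the constant term along $P_j$. These terms add up to $-\pair{f_{y_j},\Phi_{P_j}}/(s-y_j)+O(1)$. The residue of the remaining terms is the regularized inner product of $\Res E(f_s)$ and $\Phi$, which is their ordinary inner product.
\end{proof}

Write $\Res$ for $\Res_{s_l=y_l}\cdots\Res_{s_1=y_1}$, and let $w_0$ be the Weyl element $s\mapsto-s$. By induction in stages, $\rho_l$ consists of the forms $\Phi=\Res E(f_s)$ with $f_s\in\CI(s)$, and
\begin{equation}\label{adj}
\Phi_w=\Res M(ww_0,s)f_s,\qquad \pair{\Phi,\Phi'}=\pair{f_y,\Phi'_1}
\end{equation}
for every $\Phi'$ of the type of the list. In particular, among forms of this type, the kernel of $\Phi'\mapsto\Phi'_1$ is the orthogonal complement of $\rho_l$.

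\section{Local factorization of periods of Eisenstein series}

\subsection{The Rankin--Selberg integral.}
Let $V_1,V_2$ form a Bessel pair in either order. Let $\rho,\rho'$ be cuspidal on $\U(V_1),\U(V_2)$, and take their period $\sP$ to be linear in $\rho$. Suppose that $V_2\subset V_1'=V_1\oplus\Hy^d$ is a Bessel pair, with subgroup $H'=\U(V_2)N'$. For a function $\Phi$ of uniform moderate growth on $[\U(V_1')]$, let $b_{\rho'}(\Phi)$ be the projection to $\rho'$ of its Fourier coefficient along $(N',\be_{N'})$.

Choose the parabolic $P$ with Levi factor $\GL_d\times\U(V_1)$ so that $PH'$ is open, and put $H^0=P\cap H'$. Let $f_s\in\CI(s)$, where now the $\tau_i$ are any conjugate self-dual cuspidal representations with $\sum d_i=d$. Let $\CW f_s(g)\in\rho$ be the Jacquet integral of $f_s(g)$ on $\GL_d$.

\begin{prop}[Jiang--Zhang]\label{prop RS}
For $s$ sufficiently far in the positive chamber,
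$$
\pair{b_{\rho'}E(f_s),\phi'}=\int_{H^0(\BA)\backslash H'(\BA)}\sP\big(\CW f_s(g),(\rho'\otimes\be_{N'})(g)\phi'\big)\,dg .
$$
The corresponding local integrals $\CZ_v(f_s,\phi')$ converge when $s=s'+(u,\dots,u)$, with $s'$ bounded and $\mathrm{Re}\,u$ large. For arbitrary unramified data, $\CZ_v$ is the value of the local Bessel functional on the spherical vectors, multiplied by the factor at $v$ of
$$
R(s)=\prod_i\frac{L(s_i+\frac12,\tau_i\times\rho'^\vee)}{L(s_i+1,\tau_i\times\rho^\vee)\,L(2s_i+1,\tau_i,\As^{\epsilon})\prod_{j<i}L_{ij}(1+s_i-s_j)L_{ij}(1+s_i+s_j)},
$$
where $\epsilon=(-1)^{\dim V_1}$. If $V_1\subset V_2$, the projection to $\U(V_2)$ maps $H^0$ onto $H_{V_2,V_1}$.
\end{prop}

See \cite[\S\S3--4]{JZ1} and \cite[\S4]{JZ2}, and also \cite{ZhL} for the unramified computation. Several variables are obtained from one by twisting the $\tau_i$. The unramified formula for $0\ne V_2\subset V_1$ follows from the one for the opposite inclusion. Indeed, for generic Satake parameters write $\rho_v=\mu\rtimes\rho_0$, with $\rho_0$ attached to a hyperplane of $V_2$. The Bessel functional is then the integral for $(\mu,\rho_0)$, and integration in stages turns $\CZ_v$ into the integral for $(\tau\times\mu,\rho_0)$. The quotient of the two answers is $R_v(s)$. For $V_2=0$ one has the Casselman--Shalika formula.

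We shall use \emph{special sections} at $v\in S$. Fix a vector of $\tau_{l,v}[s_l]\times\dots\times\tau_{1,v}[s_1]$ supported in the big cell, whose Jacquet integral is $1$ for all $s$. Tensor it with an element of $C_c^\infty(H'(F_v))\otimes\rho_v$ and average over $H^0(F_v)$. This gives an entire section supported in $PH'$, for which $\CW f_s|_{H'}$ does not depend on $s$. So $\CZ_v(f_s,\phi')$ is constant in $s$, and it can be made nonzero if the Bessel functional is nonzero.

\begin{lem}\label{lem speh}
The map $b_{\rho'}$ kills every Eisenstein series on $\U(V_1')$ with cuspidal support $\bigotimes\tau_i\otimes\rho$ whose discrete inducing datum has a non-cuspidal general linear factor.
\end{lem}

\begin{proof}
By \cite{MW1} and Langlands' construction of the discrete spectrum, after reordering the $\tau_i$ such a series is a combination of Laurent coefficients of $\Res_{s_i-s_{i-1}=1}E(f_s)$. The hyperplane $s_i-s_{i-1}=1$ meets the domain where the $\CZ_v$ converge, and it is not a pole of $R^S(s)$. Hence it is not a pole of $b_{\rho'}E(f_s)$.
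\end{proof}

\subsection{Proof of Theorem \ref{thm main}: part (1).}
Let $\mu_\rho(\tau,u)$ be the multiplicity of $\tau[u]$ in the cuspidal support of the parameter of $\rho$. For any parameter, $\mu(\tau,u+1)\le\mu(\tau,u)$ when $u\ge0$. Put
$$m(\tau,u)=\mu_{\rho'}(\tau,u-\hf)-\mu_\rho(\tau,u).$$

\begin{prop}\label{prop rel}
Suppose that the period of $(\rho,\rho')$ is nonzero. Arrange the pairs $(\tau,u)$ with $u>0$ and $m(\tau,u)>0$ in a list. Then the tower over $\rho$ is nonzero, and $\mu_{\rho'}(\tau,u+\frac12)\le\mu_\rho(\tau,u)$ for all $u\ge0$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop RS} to the first $j$ pairs, with special sections for which the period is a nonzero constant times $R^S(s)$. If the rank is too small for $V_1'$ to contain $V_2$, add characters with generic exponents on the left; this does not affect the argument. The residue at $s_1=y_1,\dots,s_{j-1}=y_{j-1}$ is a multiple of $R_j(s_j)$, where
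\begin{equation}\label{Rj}
R_j(s)=L^S(2s+1,\tau_j,\As^\epsilon)^{-1}\prod_{(\tau,u)}L^S(s+1-u,\tau_j\times\tau^\vee)^{m_j(\tau,u)}
\end{equation}
and $m_j$ is obtained from $m$ by subtracting $1$ at $(\tau_i,\pm y_i)$ for $i<j$.

Assume inductively that, for $i<j$, we have $m(\tau_i,y_i)=1$ and $R_i$ has a simple pole at $y_i$. Then the multiple is nonzero, and $m_j(\tau,u)\le0$ for $u>y_j$. No factor of \eqref{Rj} vanishes at $y_j$, so $R_j$ has a pole of order at least $m(\tau_j,y_j)$. By Lemma \ref{lem tower}, this pole is simple, $m(\tau_j,y_j)=1$ and $\rho_j\ne0$.

Now let $u\ge0$. If $(\tau,u+1)$ is the $j$-th pair, we apply {\bf RH}(i) to $\rho_j$ and get
$$\mu_{\rho'}(\tau,u+\hf)=\mu_{\rho_j}(\tau,u+1)\le\mu_{\rho_j}(\tau,u)=\mu_\rho(\tau,u).$$
If it is not in the list, then $\mu_{\rho'}(\tau,u+\frac12)\le\mu_\rho(\tau,u+1)\le\mu_\rho(\tau,u)$.
\end{proof}

Suppose that $\sP\ne0$. Let $m$ and $m'$ be the functions attached to $(\rho,\rho')=(\sigma,\pi)$ and $(\pi,\sigma)$. The proposition, applied in both orders, shows that both are non-negative for $u>0$. The multiplicity of $\tau\boxtimes S_a$ in $\psi_\pi$ is
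$$\mu_\pi(\tau,\tfrac{a-1}2)-\mu_\pi(\tau,\tfrac{a+1}2)=m(\tau,\tfrac a2)+m'(\tau,\tfrac{a+1}2),$$
and symmetrically for $\psi_\sigma$. So \eqref{rel} holds, with $(\tau,a)$ occurring $m(\tau,a/2)$ times in $A$ and $m'(\tau,a/2)$ times in $B$. This proves part (1). \qed

\subsection{Two towers.}\label{sec two}
From now on we assume \eqref{rel}. Put $\Sigma=A\sqcup B$, $k=\sum_\Sigma d_i$, and
$$x_i=a_i/2,\qquad y_i=x_i+\hf\ \ (i\in A),\qquad y_i=x_i\ \ (i\in B).$$
The integer $k$ is odd. We have $\psi_\pi=\bigoplus_\Sigma\tau_i\boxtimes S_{2y_i-1}$, and the pairs $(\tau_i,y_i)$ are distinct by {\bf RH}(i). Order $\Sigma$ by decreasing $y_i$. We consider two representations.
\begin{itemize}
\item $\Pi$ is the top of the tower over $\sigma$ for $(\tau_i,x_i)_{i\in A}$. It lives on $\U(Y)$, where $Y=W\oplus\Hy^{\sum_Ad_i}$, and its parameter is $\psi'=\bigoplus_\Sigma\tau_i\boxtimes S_{2y_i}$.
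\item $X$ is the top of the tower over $\pi$ for $(\tau_i,y_i)_{i\in\Sigma}$. It lives on $\U(Z)$, where $Z=V\oplus\Hy^k$, and its parameter is $\bigoplus_\Sigma\tau_i\boxtimes S_{2y_i+1}$.
\end{itemize}
Both $V\subset Y$ and $Y\subset Z$ are Bessel pairs of codimension $k$. If $\sP\ne0$, the proof of Proposition \ref{prop rel} shows that $b_\pi\ne0$ on $\Pi$. For the first tower, with $\epsilon=(-1)^{\dim W}$, formula \eqref{Rj} becomes
\begin{equation}\label{Ri}
R_i(s)=\frac{\prod_{j\in A,\,j\ge i}L^S_{ij}(1+s-x_j)}{L^S(2s+1,\tau_i,\As^\epsilon)\prod_{j\in A,\,j<i}L^S_{ij}(1+s+x_j)\prod_{j\in B}L^S_{ij}(\frac12+s+x_j)} .
\end{equation}
It has a simple pole at $x_i$. Let $R_A\neq0$ be the product of the residues.

The pair $(\psi',\psi_\pi)$ is again relevant. Consequently each formula for the first tower has an analogue for the second, obtained by the substitution
\begin{equation}\label{subst}
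(A,B,x,W,V)\longmapsto(\Sigma,\varnothing,y,V,Y).
\end{equation}
In particular this defines $R_\Sigma\neq0$ and $D_\Sigma$. This subsection and the next two sections remain valid when $(\pi,A)$ and $(\sigma,B)$ are interchanged.

\section{Fourier coefficients of small representations}\label{sec fourier}

The \emph{depth} of a parameter $\psi=\bigoplus\tau_j\boxtimes S_{n_j}$, not necessarily discrete and with all $n_j\geq1$, is $\sum d_j$. At a split place $v\notin S$, the corresponding unramified representation $\psi_v$ of $\GL_m(F_v)$ is irreducibly induced from a character of a parabolic subgroup, whose number of blocks is the depth. A function has \emph{split type} $\psi$ if it generates a multiple of $\psi_v$ at each such place.

\subsection{Exchange of roots.}

\begin{lem}\label{lem van}
Let $\psi$ have depth at most $k$. Let $\exp\fu$ be a unipotent subgroup of $\GL_m(F_v)$, with a character given by a linear form $\ell$ on $\fu$. If $\psi_v$ has a nonzero equivariant functional, then $\ell=\tr(\sfy\,\cdot)$ for some matrix $\sfy$ with $\sfy^k=0$.
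\end{lem}

\begin{proof}
By \cite[Theorem 6.9]{BZ1}, some orbit of $\exp\fu$ on the flag variety carries an equivariant distribution. So $\ell$ vanishes on $\fu\cap\mathfrak q$ for a parabolic subalgebra $\mathfrak q$ with at most $k$ blocks. It is then represented by an element of $\mathfrak q^\perp$, the nilradical of $\mathfrak q$.
\end{proof}

Let $\fg=\fu(Z)$, and let $Z_0\subset Z$ be non-degenerate. Let $\sfh,\sff\in\fu(Z_0)$ belong to an $\mathfrak{sl}_2$-triple, with $[\sfh,\sff]=-2\sff$, and suppose that all Jordan blocks of $\sff$ on $Z_0$ have size $k$. Since $k$ is odd, $\sfh$ has even eigenvalues. Let $\sfz\in\fg$ be diagonalizable, with integer eigenvalues, and commute with the triple. Write $\fg=\fg'\oplus\fg''$ orthogonally, with $\fg''=\fu(Z_0^\perp)$, and assume that $\sfz$ preserves $Z_0$. For $t\ge0$ put
$$\fu_t=\fg'_{\sfh+t\sfz>1}\oplus\fg''_{\sfz>0},$$
where the subscripts are conditions on eigenvalues. This is a nilpotent subalgebra, and $\sff$ defines a character of it.

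We also allow the character defined by $\sff+\sff''$, where $\sff''\in\fg''$ has $\sfz$-weight $-2$. In that case we require $t\le1$, and that $\sfz$ lie in $\fg''$ and have even eigenvalues at most $k-1$ on $Z$. In both cases let $\CF_t$ be the Fourier coefficient along $\exp\fu_t$.

\begin{lem}\label{lem exch}
Let $\Phi$ be an automorphic form whose split type has depth at most $k$. For $t=1$ in the second case, and for large $t$ in the first,
$$\CF_0(\Phi)=\int\CF_t(u\Phi)\,du .$$
This is an iterated adelic integral over the exponentials of the graded pieces of $\fg'_{\sfh>1,\,\sfh+t\sfz<1}$. The same integrals converge locally for every functional with the equivariance of $\CF_t$. At a good place, for a spherical vector, they give the value of the integrand at $u=1$.
\end{lem}

\begin{proof}
Weights will refer to $\sfh+t\sfz$. The algebra $\fu_t$ changes only at the finitely many $t$ for which $\fw=\fg'_{1}$ is nonzero. Split $\fw=\fw^+\oplus\fw^-$ by the sign of $\sfz$, so that $\fu_{t\pm\varepsilon}=\fu_t\oplus\fw^\pm$. The commutator form on $\fw$ is $\tr(\sff[\cdot,\cdot])$. In the second case $\sff''$ does not contribute to it, because $t<1$ and the $\fg''$-component of a commutator has $\sfz$-weight $2/t>2$.

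Both $\fw^\pm$ are isotropic, and the radical of the form is the centralizer $\fc$ of $\sff$ in $\fw$. The $\sfh$-weights of $\fc$ are at most $0$, so $\fc\subset\fw^+$. In the second case $\fc=0$: a vector of $\fg'$ that centralizes $\sff$ and has nonzero $\sfz$-weight has $\sfh$-weight $1-k$.

In the first case we expand $\CF_{t-\varepsilon}$ in a Fourier series along $\fc$, and we claim that only the constant term survives. By Lemma \ref{lem van}, a character that occurs is represented at a split place by some $\sfy$ with $\sfy^k=0$. Since $\fu_t\supset\fg_{>1}$, we have $\sfy=\sff+\sfy_{-1}+(\text{higher weights})$. The component of $\sfy^k$ of weight $1-2k$ is $\delta(\sfy_{-1})$, where
$$\delta(u)=\sum_{a=0}^{k-1}\sff^a\,u\,\sff^{k-1-a}.$$
Hence $\delta(\sfy_{-1})=0$. The map $\delta$ is self-adjoint for the trace form, so $\sfy_{-1}$ is orthogonal to its image. This image is a bimodule over the commutant of $\sff$. It contains the projector onto $Z_0$: take for $u$ the map that sends the last vector of each Jordan chain to the first and kills the other basis vectors. It therefore contains every element of $\fg'$ that commutes with $\sff$, and in particular $\fc$. This proves the claim.

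Now $\fw^+/\fc$ and $\fw^-$ are in perfect duality, and \cite[Lemma 7.1]{GRS} gives
$$\CF_{t-\varepsilon}(\Phi)=\int_{\fw^-(\BA)}\CF_{t+\varepsilon}(\exp(u)\Phi)\,du.$$
Locally, equivariance under $\fw^+$ makes the integrand a Schwartz function. For unramified data it is supported on the integral points.
\end{proof}

At a split place outside $S$, the same proof identifies the twisted Jacquet modules of $\psi_v$ for the various $\fu_t$. There $\sfz$ need only be defined over $F_v$.

\subsection{The two descents of $X$.}
Let $(\sfh_1,\sff_1)$ and $(\sfh_2,\sff_2)$ be the principal pairs on $Y^\perp$ and on $Y\cap V^\perp$ which define the Bessel subgroups for $Y\subset Z$ and $V\subset Y$. Let $\CD\Phi$ be the Bessel coefficient of $\Phi$ for $Y\subset Z$, a function on $[\U(Y)]$.

\begin{prop}\label{prop L2}
For $\Phi\in X$ we have $\CD\Phi\in L^2_{\psi'}$.
\end{prop}

\begin{proof}
First let $\Phi'$ be any form of split type $\psi$. If the depth is less than $k$, then $\CD\Phi'=0$ by Lemma \ref{lem van}, because every $\sfy\in\sff_1+\fg_{\sfh_1\geq0}$ has $\sfy^{k-1}\neq0$. If the depth is $k$, then $\CD\Phi'$ has split type $\psi^-$, obtained by replacing each $S_n$ by $S_{n-1}$. To see this, use the local form of Lemma \ref{lem exch}, with $\sfz$ the projector onto $Z_0=Y^\perp$. It identifies the twisted Jacquet module with the $k$-th derivative of $\psi_v$, up to a real power of $|\det|$. By \cite{BZ2} this is $\psi_v^-$, again up to such a power. The total power is trivial if $\CD\Phi'\neq0$, because the center $[\U(1)]$ is compact.

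Now let $Q\subset\U(Y)$ be the parabolic defined by $\sfz\in\fu(Y)$, and let $\tilde Q\subset\U(Z)$ be the one defined by the same element. Lemma \ref{lem exch} gives
\begin{equation}\label{ct}
(\CD\Phi)_Q(g)=\int\CD(\Phi_{\tilde Q})(ug)\,du .
\end{equation}
The Levi factor of $Q$ normalizes the domains of integration. On each general linear block, the square roots of the two modular characters differ by $|\det|^{k/2}$, and the Jacobian of the integral is $|\det|^{-(k-1)/2}$. So \eqref{ct} shifts the exponents by $\frac12$.

The form $\Phi_{\tilde Q}$ is a finite sum of terms in which a subset $\Sigma'\subset\Sigma$ occupies the general linear blocks. The unitary factor of such a term is square integrable, of split type
$$\psi_{\Sigma'}=\bigoplus_{i\in\Sigma'}\tau_i\boxtimes S_{2y_i-1}\oplus\bigoplus_{i\notin\Sigma'}\tau_i\boxtimes S_{2y_i+1}.$$
If $y_i=\frac12$ for some $i\in\Sigma'$, the depth drops and the term is killed by $\CD$. Thus all exponents $\frac12-y_i$ that occur in \eqref{ct} are negative.

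Moreover, the cuspidal projection of the unitary factor in \eqref{ct} lies in the sum of the spaces $L^2_{\psi_{\Sigma'}^-}$. This includes the case $Q=\U(Y)$. By {\bf RH}(i), an ideal of finite codimension in the center of the enveloping algebra kills all cuspidal components of $\CD\Phi$. It therefore kills $\CD\Phi$ (\cite[I.3.4]{MW2}, \cite[\S2.9]{BCZ}). So $\CD\Phi$ is an automorphic form. It is square integrable by Langlands' criterion, and its split type is $\psi'$.
\end{proof}

\begin{prop}\label{prop geo}
There is a fixed $\gamma\in\U(V^\perp)(F)$ such that, for $\Phi\in X$,
$$b_\pi(\CD\Phi)=\int\CW\Phi_1(\gamma u)\,du,$$
where the right side is the composite of two integrals as in Lemma \ref{lem exch}.
\end{prop}

\begin{proof}
Apply the second case of Lemma \ref{lem exch}, with $Z_0=Y^\perp$, $\sfz=\sfh_2$ and $\sff''=\sff_2$. Then $\CF_0$ is the composite of the two Bessel coefficients, and $\CF_1$ is the coefficient along $\fg_{\sfh>1}$ for $\sfh=\sfh_1+\sfh_2$ and $\sff=\sff_1+\sff_2$.

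Under this triple, $V^\perp\simeq\Hy^k$ is the tensor product of $S_k$ with a Hermitian plane. The plane is hyperbolic because $k$ is odd. Let $\sfz$ act by $\pm1$ on two of its isotropic lines, and apply the first case with $Z_0=V^\perp$. For large $t$, $\CF_t$ is the Whittaker coefficient on $\GL_k$ of the constant term along a parabolic with Levi factor $\GL_k\times\U(V)$. We choose $\gamma$ to conjugate these data to the standard ones. The group $\U(V)$ normalizes everything and preserves the measures.

The constant term of $E(f_s)$ along this parabolic is a sum of Eisenstein series on $\GL_k$, indexed by choices of signs. Only the one with all signs negative has the central exponent of $\Phi$. Its Whittaker coefficient is $\CW M(w_0,s)f_s$, and the Jacquet integral is holomorphic at the dominant point $-y$. By \eqref{adj} the residue is $\CW\Phi_1$.
\end{proof}

\section{A spectral identity}

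Let $f_s$ be a section for the second tower which is special at each $v\in S$, relative to $H'=H_{Z,Y}$. Put
$$\xi_{f,v}(g)=\int_{(H^0\cap N')(F_v)\backslash N'(F_v)}\CW f_{s,v}(ug)\,\overline{\be_{N'}(u)}\,du,\qquad g\in\U(Y)(F_v).$$
This $\pi_v$-valued function does not depend on $s$. It is equivariant under $H_{Y,V}$ and compactly supported modulo that group. The functions obtained in this way are all the averages of elements of $C_c^\infty(\U(Y)(F_v))\otimes\pi_v$, and we call them \emph{test functions}.

Complete $\xi=\bigotimes_S\xi_{v}$ outside $S$ by the spherical functions supported on $H_{Y,V}(F_v)K_v$, and let $\theta_\xi$ be its Poincar\'e series. As $\pi$ is cuspidal, $\theta_\xi$ is rapidly decreasing on $[\U(Y)]$, and
\begin{equation}\label{poin}
\pair{\Psi,\theta_\xi}=\frac{\Delta_V^S}{\Delta_Y^S}\int_{H_{Y,V}(F_S)\backslash\U(Y)(F_S)}\pair{b_\pi(g\Psi),\xi(g)}\,dg .
\end{equation}

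\begin{prop}\label{prop spec}
Let $\Phi=\Res E(f_s)\in X$. Then $\CD\Phi$ and $R_\Sigma\,\theta_{\xi_f}$ have the same projection to $\Pi$. In particular, $X\ne0$ if $\sP\ne0$.
\end{prop}

\begin{proof}
Let $\chi$ be the cuspidal datum $\bigotimes_A\tau_i\otimes\sigma$, so that $\Pi\subset L^2_\chi$. A point of the spectrum of $L^2_\chi$ has the Hecke eigenvalues of
$$\psi(z)=\psi_\sigma\oplus\bigoplus_{i\in A}\big(\tau_i[z_i]\oplus\tau_i[-z_i]\big)$$
for some $z\in\mathbb C^A$. Let $\Theta\in L^2_\chi$ be a pseudo-Eisenstein series, and let $\mu$ be the spectral measure of the pair $(\theta_{\xi_f},\Theta)$. It is rapidly decreasing. By Lemma \ref{lem speh}, \eqref{poin} and {\bf RH}(i), it is carried by points whose coordinates are either imaginary or in a fixed finite subset of $\frac12\BZ$.

Take $s$ far in the positive chamber. Only the open orbit contributes to $\CD E(f_s)$, because of the support of $f_s$. So $\CD E(f_s)$ is the Poincar\'e series of $\bigotimes_v\xi_{f,v}$, the product now being over all places. For $v\notin S$, Proposition \ref{prop RS} says that replacing the basic function by $\xi_{f,v}$ multiplies each spectral component by the local factor of $R(s;z)$. Here $R(s;z)$ is $R(s)$ for $\rho=\pi$, with $\psi(z)$ in place of $\rho'$. The Euler product converges uniformly in $z$. Making the replacement at finitely many places and passing to the limit, we get
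\begin{equation}\label{sp1}
\pair{\CD E(f_s),\Theta}=\int R^S(s;z)\,d\mu(z).
\end{equation}

Write $R^S(s;z)=n(s,z)/e(s)$, where
$$n(s,z)=p(s)\prod_{i\in\Sigma}L^S(s_i+\hf,\tau_i\times\psi(z)^\vee).$$
Here the polynomial $p$ removes the poles coming from $\psi_\sigma$ and from the half-integral coordinates, and $e(s)$ does not depend on $z$. The remaining poles of $n$ are at $s_i=\frac12\pm z_j$ with $z_j$ imaginary. Since L-functions grow polynomially in vertical strips, \eqref{sp1} continues to the region where all $\mathrm{Re}\,s_i>\frac12$.

The point $y$ may lie on the boundary of this region. To reach it, we multiply the Paley--Wiener datum of $\Theta$ by $q(z)=\prod z_j^{2m}$, and call the result $q\Theta$. This multiplies $\mu$ by $\bar q$ (cf. \cite[III.2]{MW2}). The iterated residue $c(z)=\Res R^S(s;z)$ is a finite linear combination of derivatives of $n(\cdot,z)$ at $y$, with orders and coefficients that depend only on $e$. For large $m$, the corresponding derivatives of $n(s,z)\bar q(z)$ are dominated by an integrable function, uniformly for real $s$ near $y$ with all $s_i\geq\frac12$. Therefore
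$$\pair{\CD\Phi,q\Theta}=\int c(z)\,\bar q(z)\,d\mu(z).$$

Apply this identity to all Hecke translates of $\Theta$ outside $S$. By Proposition \ref{prop L2} and the Stone--Weierstrass theorem, only the atom $\psi(z)=\psi'$ contributes. There $c(z)=R_\Sigma$ and $q(z)=q(x)\ne0$. As the $\Theta$ are dense in $L^2_\chi$, the functions $\CD\Phi$ and $R_\Sigma\theta_{\xi_f}$ have the same projection to $L^2_\chi\cap L^2_{\psi'}$. Finally, if $\sP\ne0$, then $b_\pi\ne0$ on $\Pi$, and so some $\theta_\xi$ is not orthogonal to $\Pi$.
\end{proof}

\part{Local theory}

\section{Normalized intertwining operators}\label{sec hol}

At step $i$ of the first tower we normalize the local operator by
$$M^\natural_{i,v}(s)=\prod_{j\in A,\,j<i}\gamma_v(s-x_j,\tau_i\times\tau_j^\vee)\prod_{j\in B}L_{ij,v}(\hf+s-x_j)^{-1}\cdot M_v(s).$$
Start with $\sigma_{0,v}=\sigma_v$. If $M^\natural_{i,v}(s)$ is holomorphic and nonzero at $x_i$ on $\tau_{i,v}[s]\rtimes\sigma_{i-1,v}$, let $\sigma_{i,v}$ be its image there. The local tower is \emph{regular} if this happens at every step. In that case the composite is a map $M^\natural_{A,v}:\CI_v(x)\to\CI_v(-x)$, whose image we call $\Pi_v$. The substitution \eqref{subst} defines the same notions for the second tower.

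By the Gindikin--Karpelevich formula and the functional equation of $L_{ij}$, the global operator at step $i$ is $r_i(s)\bigotimes_SM^\natural_{i,v}(s)$, where
\begin{equation}\label{ri}
\frac{r_i(s)}{R_i(s)}=\frac{L^S(2s,\tau_i,\As^\epsilon)\prod_{j\in A,\,j<i}L^S_{ij}(1+x_j-s)\prod_{j\in B}L_{ij}(\frac12+s-x_j)}{\prod_{j\in A,\,j\ge i}L^S_{ij}(s+x_j)} .
\end{equation}
The factors with $j\in B$ are finite at $x_i$, since a pole would force a repeated summand in $\psi_\pi$ or $\psi_\sigma$. The rest of the quotient is finite and nonzero there; when $x_i=\frac12$, the Asai pole cancels the pole of $L^S_{ii}$. So $r_i$ has at most a simple pole at $x_i$, and all the $r_i$ have poles exactly when $L_{AB}\ne0$. For the second tower they always do.

\begin{lem}\label{lem hol}
Let $\rho$ be an irreducible discrete representation having the type of some list, with parameter $\bigoplus\tau_j\boxtimes S_{n_j}$. Let $\tau$ be unitary and cuspidal, and let $y\in\frac12\BZ$ be positive, with $2y\ne n_j$ for all $j$. Put
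$$\nu_\rho(s)=\prod_jL\big(s-\tfrac{n_j-1}2,\tau\times\tau_j^\vee\big).$$
Then for every place $v$ the operator $\nu_{\rho,v}(s)^{-1}M_v(s)$ on $\tau_v[s]\rtimes\rho_v$ is holomorphic at $y$.
\end{lem}

\begin{proof}
Enlarge $S$ to contain $v$ and the ramification of all the data. We twist $\tau$ by a unitary Hecke character $\chi=\chi_1\chi_2$ of $E$.

The character $\chi_2$ is unramified at the finite places, and has the form $|\cdot|^{\sqrt{-1}\theta}$ at each archimedean place. We take it trivial at one place $\tilde v$ above $v$, with each $\theta$ at an archimedean place other than $\tilde v$ outside a prescribed finite set. For archimedean $v$ this is possible by Dirichlet's unit theorem. For finite $v$ we use $|\cdot|^{\sqrt{-1}\theta}$ with $\theta\in2\pi\BZ/\log q_v$, which is trivial at all places above $v$. Next, $\chi_1=\chi_0\circ\mathrm N_{E/F}$, where $\chi_0$ has large prime order, is trivial at $v$, and is unramified and nontrivial at the other finite places of $S$. It exists by the Grunwald--Wang theorem.

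With these choices $\tau\chi$ is not conjugate self-dual. Also, the local factor of $\nu_\rho$ for $\tau\chi$ is finite at $y$ at every $u\neq v$ that lies in $S$ or ramifies in $\chi$. Since an unnormalized intertwining operator never vanishes, the normalized operators at these places do not vanish at $y$.

The Eisenstein series for $\tau\chi[s]\rtimes\rho$ is holomorphic at $y$. Otherwise, as in Lemma \ref{lem tower}, its leading coefficient would be square integrable, and its Hecke eigenvalues would contradict {\bf RH}(i). So the global operator is holomorphic at $y$. It is the product of the normalized local operators at the places just considered and at $v$, of the completed $\nu_\rho(s)$, and of partial L-functions that do not vanish at $y$. No argument in $\nu_\rho(y)$ equals $\frac12$, so $\nu_\rho(y)\neq0$. Hence the normalized operator at $v$ has no pole.

This proves the lemma if $\chi_v=1$. In the remaining case $v$ is archimedean and split. Then $M_v$ is a product of three operators for general linear groups, attached to the pairs formed from $\rho_v$ and the two components of $\tau_v$. The middle one converges at $y$. After the twist, the two operators involving the conjugate place of $\tilde v$ are isomorphisms at $y$. So the normalized operator for $(\tau_{\tilde v},\rho_v)$ is holomorphic, and we repeat the argument with the other place above $v$.
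\end{proof}

\begin{prop}\label{prop reg}
If $\sP\ne0$, then both towers are regular at every $v\in S$, and $L_{AB}\ne0$.
\end{prop}

\begin{proof}
Both global towers are nonzero, by Propositions \ref{prop rel} and \ref{prop spec}. So each global operator has a pole, while $r_i$ has at most a simple one. It therefore suffices to show, by induction on $i$, that the $M^\natural_{i,v}$ are holomorphic. At the point in question, their normalizing factors agree with those of Lemma \ref{lem hol} up to units.

For the second tower, the lengths $n_j$ at step $i$ are $2y_j+1$ for $j<i$ and $2y_j-1$ for $j\ge i$. None equals $2y_i$, so the lemma applies to every irreducible constituent. For the first tower, the indices $j\in B$ with $a_j=a_i$ are an obstruction. We remove it by lengthening these summands.

\emph{Step 1.} Interchange $\pi$ and $\sigma$. The second tower becomes a tower $X'$ over $\sigma$, with exponents $y'_j=x_j$ on $A$ and $y'_j=x_j+\frac12$ on $B$. In its list we keep the order on $A$, and we put $A$ first in case of ties. By Proposition \ref{prop spec}, \eqref{adj} and \eqref{ct}, some $\Phi\in X'$ has $\Phi_w\ne0$ for an ordering $w$ with all of $B$ to the left of all of $A$.

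This $w$ does not invert a pair $j,j'$ with $\tau_j\simeq\tau_{j'}$ and $y'_j=y'_{j'}+1$. Otherwise a constant term of $\Phi$ would yield a square integrable form whose type contains $j'$ but not $j$. Its parameter would contain $\tau_j\boxtimes S_{2y'_j-1}$ twice. By \cite{MW1}, all rank one factors of $M(w,-s)$ are therefore holomorphic at $y'$.

Fix $i\in A$. Put $A_i=\{j\in A:j<i\}$ and $B_i=\{j\in B:x_j\ge x_i\}$, and let $C$ be the set of remaining indices other than $i$. Consider the orderings
$$w'=(C,i,B_i,A_i),\qquad w''=(C,B_i,i,A_i),$$
each group being in the standard order. The inversions of $w'$ are among those of $w''$, and these are among those of $w$. By \eqref{adj}, $\Phi_{w''}$ is nonzero, and it is the image of $\Phi_{w'}$ under an operator that involves only general linear factors.

By the remark after \eqref{adj}, there is thus an irreducible $\sigma^\circ\subset\sigma_{i-1}$ that occurs in the constant terms of $\Phi$ along both $(C,i,B_i)$ and $(C,B_i,i)$. From the second of these and Lemma \ref{lem tower}(2), the global operator on $\tau_i[s]\rtimes\sigma^\circ$ has a pole at $x_i$. From the first, we get an irreducible $\rho$ of type $A_i\cup B_i$ which embeds in
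$$\Big(\prod_{j\in B_i}\tau_j[-y'_j]\Big)\rtimes\sigma^\circ .$$
The parameter of $\rho$ has no summand of length $2x_i$, so Lemma \ref{lem hol} applies to it.

\emph{Step 2.} At $v$, factor the operator for $\tau_i[s]\rtimes\rho$ as $M_\rho=M_3M_{\sigma^\circ}M_1$. Here $M_1$ moves $\tau_i[s]$ to the right of the $B_i$-factors, and $M_3$ moves $\tau_i[-s]$ back to their left. The usual normalizing factor of $M_3$ is $\nu_{\rho,v}/\nu_{\sigma^\circ,v}$, up to a unit. The inverse of the normalized $M_3$ is a normalized operator at the positive differences $y'_j-x_i$, and it is holomorphic by \cite[I.10]{MW1}. Hence $\nu_{\sigma^\circ,v}^{-1}M_{\sigma^\circ}M_1$ is holomorphic at $x_i$.

Apply this to sections $f$ given on the big cell by a test function times a vector of $\rho_v$. The integral $M_1$ runs over a subgroup of the cell. So, after applying linear forms to the $B_i$-factors, the values of $M_1f$ give all sections of the same kind of $\tau_{i,v}[s]\rtimes\sigma^\circ_v$. Their translates span a dense subspace, and therefore $\nu_{\sigma^\circ,v}^{-1}M_{\sigma^\circ}$ is holomorphic.

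Finally, replace $\sigma^\circ_v$ by any other constituent of $\sigma_{i-1,v}$. The result is still a constituent of $\sigma_{i-1}$, so its global operator has at most a simple pole. Since the one for $\sigma^\circ$ has a pole, the new local operator is no more singular than the old one.
\end{proof}

\section{Local spherical characters}\label{sec local}

\subsection{The local form.}
Fix a place $v$ and invariant inner products on $\pi_v$ and $\sigma_v$. Everything in this subsection is local. Consider the following conditions.
\begin{itemize}
\item[(a)] There is a nonzero Bessel functional $\ell_v$ on $\pi_v\otimes\bar\sigma_v$.
\item[(b)] Both local towers are regular.
\item[(c)] Up to a scalar of modulus one, $\pair{f,M^\natural_{A,v}f'}$ defines an inner product on $\Pi_v$. The integral $\CZ_v$ for the first tower, formed with $\bar\ell_v$, is meromorphic and has an iterated limit at $s=x$. This limit is nonzero and factors through $\Pi_v$.
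\end{itemize}
Assume them. For a test function $\xi$, put $\CZ_v(f,\xi)=\int\CZ_v(gf,\xi(g))\,dg$, where $g$ runs over $H_{Y,V}(F_v)\backslash\U(Y)(F_v)$. We define two spherical characters:
\begin{align*}
J_v(\xi,\xi')&=\sum_{f}\overline{\CZ_v(f,\xi)}\,\CZ_v(f,\xi'),\\
I_v(f,\xi')&=\int\Big\langle\int\CW M^\natural_{\Sigma,v}f_y(\gamma ug)\,du,\ \xi'(g)\Big\rangle\,dg .
\end{align*}
In the first, $f$ runs over an orthonormal basis of $\Pi_v$. In the second, $f$ is a special section for the second tower, and the inner integral is the local one from Proposition \ref{prop geo}. Both pairings are invariant under $\U(Y)(F_v)$. The last condition says that $J_v$ occurs in $I_v$ with a coefficient $c_v$.
\begin{itemize}
\item[(d)] There is a constant $c_v$ with the following property. For each irreducible $\Pi_v^\circ\subset\Pi_v$, some $T$ in the Hecke algebra of $\U(Y)(F_v)$ satisfies $\Pi^\circ_v(T)\ne0$ and
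\begin{equation}\label{cv}
I_v(Tf,\xi')=c_v\,J_v(T\xi_f,\xi')\quad\text{for all }f,\xi'.
\end{equation}
\end{itemize}
For a given $c_v$, the $T$ satisfying \eqref{cv} form a two-sided ideal. If two ideals act nontrivially on an irreducible representation, so does their product. Hence $c_v$ is determined by any one constituent on which $\CZ_v\ne0$.

\begin{defn}
If {\rm(a)--(d)} hold, put
$$\alpha_v^\natural(\phi_v,\phi_v')=\Big|\frac{c_v\,D_{A,v}D_{B,v}}{\Delta_{V,v}}\Big|\,|\ell_v(\phi_v,\phi'_v)|^2 .$$
Otherwise put $\alpha_v^\natural=0$. This is the definition for the measure $dh_v$ of \S\ref{sec not}; for a multiple of that measure we take the same multiple of $\alpha^\natural_v$.
\end{defn}

The quotient $\alpha_v^\natural/(\|\phi_v\|^2\|\phi_v'\|^2)$ is independent of $\ell_v$ and of the inner products.

\subsection{The global constants.}
Let $r_A$ be the product of the residues of the $r_i$. Put
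$$\Lambda=\prod_{i\in A}\Res_{s=1}L^S_{ii}(s),\qquad\omega_A=\prod_{j<i\text{ in }A}L^S_{ij}(1+x_j-x_i),$$
and define $r_\Sigma,\omega_\Sigma$ by \eqref{subst}. Write $\beta=\beta_A+\beta_B$ according to the index sets. At $s=x_i$, the quotient $L^S(2s,\tau_i,\As^\epsilon)/L^S_{ii}(s+x_i)$ equals $1/L^S(2x_i,\tau_i,\As^{-\epsilon})$ if $x_i>\frac12$, and half of this if $x_i=\frac12$. So \eqref{ri} and \eqref{Ri} give
$$
\frac{r_A}{R_A}=2^{-\beta_A}\frac{\omega_AL_{AB}}{D_A^S},\qquad
\frac{r_\Sigma}{R_\Sigma}=2^{-\beta_B}\frac{\omega_\Sigma}{D_\Sigma^S},\qquad
\frac{R_A}{\Lambda}=\frac{\omega_AD_B^S}{D_\Sigma^S},
$$
where $D_\Sigma=\prod_iL(2y_i,\tau_i,\As^{(-1)^{\dim W}})\prod_{j<i}L_{ij}(y_i+y_j)$. Consequently
\begin{equation}\label{const}
\frac{r_\Sigma}{\omega_\Sigma R_\Sigma}\cdot\frac{\Lambda\,r_A}{R_A^2}=2^{-\beta}\frac{L_{AB}}{D_A^SD_B^S}.
\end{equation}

\subsection{Completion of the proof of Theorem \ref{thm main}: part (2).}
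Normalize the local inner products on $\pi$ and $\sigma$ so that their products over $S$ are the Petersson products. Suppose that (b) holds at all $v\in S$ and that $L_{AB}\ne0$. This is so whenever either side of \eqref{main} is not identically zero, by Proposition \ref{prop reg} and the definition of $\alpha_v^\natural$.

Then $\Pi=\bigotimes_S\Pi_v$. For $\Phi=\Res E(f_s)\in X$ we have $\Phi_1=r_\Sigma\bigotimes_SM^\natural_{\Sigma,v}f_{y,v}$, and the Jacquet integrals outside $S$ contribute $\omega_\Sigma^{-1}$. Proposition \ref{prop geo} and \eqref{poin} yield
\begin{equation}\label{geo}
\pair{\CD\Phi,\theta_{\xi'}}=\frac{\Delta_V^S}{\Delta_Y^S}\,\frac{r_\Sigma}{\omega_\Sigma}\prod_{v\in S}I_v(f_v,\xi'_v).
\end{equation}

Any irreducible $\Pi^\circ=\bigotimes\Pi^\circ_v\subset\Pi$ can be \emph{isolated}: there is $T=\bigotimes_ST_v$ which is nonzero on $\Pi^\circ$ and kills all other $K^S$-fixed constituents of $L^2_{\psi'}$. Indeed, by admissibility a product of idempotents leaves only finitely many constituents. By {\bf RH}, each of the others differs from $\Pi^\circ$ at some place of $S$, and it can be killed there.

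\emph{The case $\sP=0$.} Suppose that the right side of \eqref{main} is not identically zero. Then (a)--(d) hold at each $v\in S$, with $c_v\ne0$. Choose $\Pi^\circ$ with $\CZ_v\ne0$ on every $\Pi^\circ_v$. Multiplying ideals, we find a $T$ that isolates $\Pi^\circ$ and satisfies \eqref{cv} at every $v\in S$. By \eqref{geo}, $\pair{\CD(T\Phi),\theta_{\xi'}}\ne0$ for suitable $f$ and $\xi'$. But $\CD(T\Phi)=T\CD\Phi$ lies in $\Pi^\circ$, by Proposition \ref{prop L2}. So $b_\pi\ne0$ on $\Pi$, and Proposition \ref{prop RS} gives $\sP\ne0$, a contradiction. Both sides of \eqref{main} therefore vanish.

\emph{The case $\sP\neq0$.} Condition (a) holds, and we may write $\sP=\kappa\prod_S\ell_v$ with $\kappa\neq0$. For $\Psi=\Res E(f_s)\in\Pi$, formulas \eqref{adj} and \eqref{pet} give
$$\|\Psi\|^2=\frac{\Delta_W^S}{\Delta_Y^S}\,\Lambda\,r_A\prod_{v\in S}\pair{f_v,M^\natural_{A,v}f_v}.$$
This proves the first half of (c).

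Next, Proposition \ref{prop RS} reads
$$\pair{b_\pi E(f_s),\phi}=\frac{\Delta_W^S}{\Delta_V^S}\,\bar\kappa\,R^S(s)\prod_{v\in S}\CZ_v(f_{s,v},\phi_v).$$
Take special sections at all places of $S$ but one. We see that the remaining $\CZ_v$ is meromorphic. It has an iterated limit at $x$, since at each step $R_i$ has a simple pole and the Eisenstein series has at most a simple pole. The limit factors through $\Pi_v$, and it is nonzero on some special section. So (c) holds. Taking residues and using \eqref{poin}, we get
\begin{equation}\label{spec}
\pair{\mathrm{pr}_\Pi\theta_\xi,\theta_{\xi'}}=\frac{\Delta_W^S}{\Delta_Y^S}\,|\kappa|^2\,\Big|\frac{R_A^2}{\Lambda\,r_A}\Big|\prod_{v\in S}J_v(\xi_v,\xi_v').
\end{equation}

Let $T$ isolate $\Pi^\circ$, and let $\Phi\in X$ come from a special section $f$. By Propositions \ref{prop L2} and \ref{prop spec},
$$\CD(T\Phi)=R_\Sigma\,\mathrm{pr}_\Pi\theta_{T\xi_f}.$$
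Comparing \eqref{geo} with \eqref{spec}, we obtain
$$\prod_{v\in S}I_v(T_vf_v,\xi'_v)=c\prod_{v\in S}J_v(T_v\xi_{f,v},\xi'_v),$$
where $c\neq0$ does not depend on $\Pi^\circ$ or $T$, and
\begin{equation}\label{kappa}
|\kappa|^2=|c|\,\frac{\Delta_V^S}{\Delta_W^S}\,\Big|\frac{r_\Sigma}{\omega_\Sigma R_\Sigma}\cdot\frac{\Lambda\,r_A}{R_A^2}\Big| .
\end{equation}
Choose $\Pi^\circ$ with $\CZ_v\ne0$ on every $\Pi_v^\circ$, and separate variables. This gives \eqref{cv}, with constants such that $\prod_Sc_v=c$. Changing $\Pi_v^\circ$ at a single place shows that the same $c_v$ serves for every constituent. Hence (d) holds.

Now \eqref{kappa} and \eqref{const} give
\begin{align*}
|\sP(\phi,\phi')|^2&=2^{-\beta}\,\frac{\Delta_V^S}{\Delta_W^S}\,\Big|\frac{L_{AB}}{D_A^SD_B^S}\Big|\prod_{v\in S}|c_v|\,|\ell_v(\phi_v,\phi_v')|^2\\
&=2^{-\beta}\,\frac{|\sL(\pi,\sigma)|}{\Delta_W^S}\prod_{v\in S}\alpha_v^\natural(\phi_v,\phi_v').
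\end{align*}
The factor $(\Delta_W^S)^{-1}$ is absorbed when the measures of \S\ref{sec not} are replaced by a factorization of the Tamagawa measure. This is \eqref{main}. \qed

\subsection{Concluding remarks.}
The two questions left open in Remark \ref{rem short} are local. For tempered data we expect $\alpha_v^\natural$ to be the normalized Ichino--Ikeda integral at each place, in analogy with the local identity formulated in \cite{LM}. For a non-generic parameter, $\pi_v\otimes\sigma_v$ may still be tempered. By uniqueness of Bessel functionals, $\alpha_v^\natural$ is then a constant multiple of the integral of matrix coefficients, provided that this integral is nonzero. We have not evaluated the constant.

\end{document}
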